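\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\p{\partial}
\def\pb{\bar\partial}
\def\e{\varepsilon}
\def\R{{\mathbb R}}
\def\Hcal{{\mathcal H}}
\def\Mcal{{\mathcal M}}
\def\Ccal{{\mathcal C}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Tau function and the isoperiodic foliation]{Tau function and Lyapunov exponents\\ of the isoperiodic foliation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Hodge bundle along Brownian paths in the isoperiodic (Rel) foliation of the moduli space of holomorphic 1-forms. On every $GL^+(2,\R)$-orbit closure, the mean sum of the non-negative Lyapunov exponents equals $\pi/12$ times a Siegel--Veech constant. This constant counts saddle connections between distinct zeros, weighted by the vanishing orders of the Bergman tau function. The result is the isoperiodic counterpart of the Eskin--Kontsevich--Zorich formula. For the strata we also prove that the spectrum is simple, apart from two trivial zero exponents.
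\end{abstract}
\maketitle

Korotkin and Zograf computed the divisor of the Bergman tau function for holomorphic 1-forms in \cite{KZ1} and for 1-forms with simple poles in \cite{KZ2}. It has components of three kinds: irreducible nodal curves, reducible curves, and forms with a multiple zero. The first kind has a well-known dynamical meaning. It accounts for the cylinder term in the formula of Eskin, Kontsevich and Zorich \cite{EKZ},
\[
\lambda_1+\ldots+\lambda_g=\frac1{12}\sum_j\frac{m_j(m_j+2)}{m_j+1}+\frac{\pi^2}{3}\,c_{area}\,,
\]
for the Lyapunov exponents of the Teichm\"uller flow. The other two kinds do not appear in this formula. In this note we show that they govern the Lyapunov exponents of the second natural foliation of the moduli space, the isoperiodic one.

The ergodic theory of this foliation was developed in \cite{Mc,CDF,CW}, among other works. In particular, Chaika and Weiss \cite{CW} showed that the straight-line flows along its leaves have zero entropy. We consider Brownian motion on the leaves instead. (For Brownian exponents over a compact K\"ahler manifold see \cite{DD}.) Theorem \ref{main} gives the sum of the exponents on an arbitrary orbit closure. Theorem \ref{simple} is the analog for the strata of the theorems of Forni \cite{Fo} and Avila--Viana \cite{AV}. We do not compute individual exponents beyond genus two.

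Let us fix the notation. Let $\Hcal(m_1,\ldots,m_n)$ be the stratum of pairs $x=(C,v)$, where $C$ is a smooth complex curve of genus $g\ge2$ and $v$ is a holomorphic 1-form with labeled zeros $z_1,\ldots,z_n$ of orders $m_j\geq 1$. The metric $|v|^2$ has cone angle $2\pi\theta_j$ at $z_j$, where $\theta_j=m_j+1$. We add a level structure to remove orbifold points.

Let $\Mcal$ be a $GL^+(2,\R)$-orbit closure, for example a component of the stratum. By \cite{EMi,EMM} it is a properly immersed manifold given by real linear equations in period coordinates. Lebesgue measure induces an ergodic $SL(2,\R)$-invariant probability measure $\nu$ on its unit area locus $\Mcal_1$.

A vector $\rho=(\rho_1,\ldots,\rho_n)\in\R^n$ defines a class in $H^1(C,\{z_j\};\R)$ by $\rho(\gamma)=\rho_j-\rho_i$ for a path $\gamma$ from $z_i$ to $z_j$. We call $\rho$ an \emph{isoperiodic vector} if this class is nonzero and tangent to $\Mcal$. For small $s\in\mathbb C$ the point $x+s\rho\in\Mcal$ is then defined in period coordinates. It is obtained from $x$ by displacing each zero $z_j$ by $s\rho_j$, with the absolute periods fixed. These local translations preserve the area and the measure $\nu$. We write $\p,\pb$ for the derivatives in $s,\bar s$ at $s=0$.

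Linearly independent isoperiodic classes $\rho^1,\ldots,\rho^d$ define a foliation of $\Mcal_1$ with leaves of complex dimension $d$. For maximal $d$ this is the full isoperiodic foliation. \emph{Brownian motion} on the leaves is the process
\begin{equation}\label{bm}
x_t=x_0+s^1_t\rho^1+\ldots+s^d_t\rho^d\,,
\end{equation}
continued along the path. Here $x_0$ has law $\nu$, and the $s^a_t$ are independent standard planar Brownian motions. Its generator is $2\sum_a\p_a\pb_a$.

Denote by $\ell(x)$ the length of the shortest saddle connection. The sets $\{\ell\geq\e\}\subset\Mcal_1$ are compact. Locally $\ell$ is the minimum of finitely many functions $|\int_\gamma v|$, so it is uniformly Lipschitz along the leaves. We use three known facts.
\begin{itemize}
\item[(A)] The number $N(x,L)$ of saddle connections of length at most $L$ satisfies $\int N(x,L)\,d\nu=const\cdot L^2<\infty$ \cite{Ve,EM}. In particular, $\nu\{\ell\leq\e\}=O(\e^2)$.
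\item[(B)] For small $L$ one has $N(x,L)=O\big((L/\ell(x))^{3/2}\big)$ (\cite{EM}, Theorem 5.1).
\item[(C)] The set of $x$ with two non-parallel saddle connections of length at most $\e$ has measure $o(\e^2)$ \cite{AMY}.
\end{itemize}
Constants in $O(\cdot)$ depend only on $\Mcal$ and on the isoperiodic vectors.

We now describe the Siegel--Veech constant that enters the answer. Call $x$ \emph{typical} if any two parallel saddle connections on it define proportional linear functionals on $T_x\Mcal$. Almost every $x$ is typical, since two non-proportional functionals have a real ratio only on a null set.

Fix an isoperiodic vector $\rho$ and a typical $x$. Let $G\subset C$ be the union of all saddle connections in one direction. It is a graph, possibly disconnected, with a bounded number of edges. The ratio $\rho(\gamma)/\int_\gamma v$ is the same for all edges $\gamma$ of $G$. If it is nonzero, we call $G$ a \emph{collapsing graph} and put
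\[
s_G=-\frac{1}{\rho(\gamma)}\int_\gamma v\,.
\]
This is the value of $s$ at which the periods of all edges vanish.

Since $\rho$ vanishes on closed paths, $v$ has zero periods on a collapsing graph. A \emph{face} of $G$ is a boundary component of the surface cut along $G$. All corner angles $\alpha$ of a face $f$ are positive multiples of $\pi$, and the total turning $\sum(\alpha-\pi)$ equals $2\pi\theta_f$ for an integer $\theta_f$. We have $\theta_f\geq1$, because a face without turning has a nonzero period. When $G$ is shrunk, the face $f$ becomes a cone point of angle $2\pi\theta_f$.

\begin{definition}
Put $\kappa(\theta)=\theta-1/\theta$. The weight of a collapsing graph is
\begin{equation}\label{weight}
k(G)=\sum_{z_j\in G}\kappa(\theta_j)-\sum_{f}\kappa(\theta_f)\,,
\end{equation}
where $f$ runs over the faces of $G$. The constant $c(\Mcal,\rho)$ is defined by the identity
\begin{equation}\label{SV}
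\int_{\Mcal_1}\sum_G k(G)\,h(s_G)\,d\nu=c(\Mcal,\rho)\int_{\mathbb C}h(s)\,d^2s\,,\qquad h\in C_c(\mathbb C)\,,
\end{equation}
where $G$ runs over all collapsing graphs on $x$.
\end{definition}

Such a constant exists by the argument of Veech \cite{Ve}. The numbers $k(G)$ and $a_G=\min_{\gamma\subset G}|\rho(\gamma)|$ take finitely many values, and the shortest edge of $G$ has length $a_G|s_G|$. For fixed values of $k(G)$ and $a_G$, the mean distribution of the points $s_G$ is an $SL(2,\R)$-invariant measure on $\mathbb C\setminus\{0\}$. It is locally finite by (A), so it is a multiple of Lebesgue measure.

Next we recall what is needed about the tau function, see \cite{Fay,KK}. Choose a symplectic basis $\{a_i,b_i\}$ of homology. Let $v_1,\ldots,v_g$ be the normalized holomorphic 1-forms, $\Omega$ the period matrix, $Y={\rm Im}\,\Omega$, and $B(y,y')$ the canonical bidifferential with zero $a$-periods. The \emph{Schiffer bidifferential}
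\[
L(y,y')=B(y,y')-\pi\sum_{i,k}(Y^{-1})_{ik}\,v_i(y)v_k(y')
\]
does not depend on the basis. In a local coordinate $\xi$ write
\[
L=\Big(\frac1{(\xi-\xi')^2}+H(\xi,\xi')\Big)d\xi\,d\xi'\,,\qquad S(\xi)=6H(\xi,\xi)\,.
\]
Then $S$ is a projective connection. If $w$ is a local primitive of $v$ and $\{w,\xi\}$ is its Schwarzian derivative, then $Q=(S-\{w,\xi\})\,d\xi^2$ is a meromorphic quadratic differential on $C$ with poles only at the $z_j$. In any coordinate in which $w=\xi^\theta$ we have $\{w,\xi\}=(1-\theta^2)/2\xi^2$, and therefore
\begin{equation}\label{local}
\frac{wQ}{v}=\Big(\frac{\kappa(\theta)}2+\frac{\xi^2S(\xi)}{\theta}\Big)\frac{d\xi}{\xi}\,.
\end{equation}
Put
\[
\varphi_j=\res_{z_j}\frac Qv\,,\qquad \varphi=\sum_{j=1}^n\rho_j\varphi_j\,,\qquad \Lambda_\rho=-\p\pb\log\det Y\,.
\]
These are real-analytic functions on $\Mcal$. In the normalization of \cite{KZ1,KZ2}, the defining equations \cite{KK} of the tau function give
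\begin{equation}\label{tau}
\p\log\big(|\tau|^2(\det Y)^{24}\big)=-4\varphi\,.
\end{equation}
Thus $\varphi$ is essentially the logarithmic derivative of the invariant norm of $\tau$. Our proofs use only $\varphi$.

As in \cite{EKZ}, we integrate a curvature identity over the thick part of the moduli space and evaluate the boundary term. There the boundary term is controlled through determinants of Laplacians. Here the residue theorem and a Grunsky-type inequality do this for all degenerations at once.

\begin{lemma}\label{curv}
We have $\Lambda_\rho\geq0$ and $\pb\varphi=6\Lambda_\rho$.
\end{lemma}
\begin{proof}
Let $\chi$ be a smooth function on $C$ equal to $\rho_j$ near each $z_j$. The point $x+s\rho$ is represented by the closed form $v+s\,d\chi$, whose Beltrami coefficient is $s\chi_{\bar w}+O(s^2)$. Rauch's formula and Stokes' theorem give
\[
\p\Omega_{ik}=\int_C\frac{v_iv_k}{v}\wedge d\chi=2\pi\sqrt{-1}\;T_{ik}\,,\qquad
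T_{ik}=\sum_j\rho_j\res_{z_j}\frac{v_iv_k}{v}\,.
\]
Since $\Omega$ is holomorphic in $s$, we get $\p Y=\pi T$ and $\pb Y=\pi\overline T$. Hence
\[
\Lambda_\rho=\pi^2\tr\big(Y^{-1}\overline T\,Y^{-1}T\big)\geq0\,.
\]
The bidifferential $B$ is also holomorphic in $s$. So $\varphi$ is the sum of a holomorphic function and $-6\pi\tr(Y^{-1}T)$. It remains to use $\pb Y^{-1}=-\pi Y^{-1}\overline T\,Y^{-1}$.
\end{proof}

The next lemma is a version for compact curves of an inequality of Bergman and Schiffer \cite{BS}. Its constant does not depend on $C$.

\begin{lemma}\label{grunsky}
Let a coordinate $\xi$ identify an open subset of $C$ with a round disc or annulus $D\subset\mathbb C$. Then $|S(\xi)|\leq12\pi K_D(\xi)$, where $K_D$ is the Bergman reproducing kernel of $D$ on the diagonal. Consequently:
\begin{enumerate}
\item $\varphi_j=O(1/\ell_j)$, where $\ell_j$ is the length of the shortest saddle connection starting at $z_j$;
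\item if $D=\{a<|\xi|<b\}$ with $b/a\geq2$, then $\xi^2S(\xi)=O\big(1/\log(b/a)\big)$ on the core circle $|\xi|=\sqrt{ab}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $L=\p_y\p_{y'}\mathcal G$, where $\mathcal G$ is a Green function of $C$ with singularity $\log|\xi-\xi'|^2$. Hence the singular integral operator with kernel $-L/\pi$ sends the $(0,1)$-part of any exact form to its $(1,0)$-part, and it annihilates antiholomorphic forms. The two parts of an exact form have equal $L^2$-norms. By the Hodge decomposition, the operator has norm at most $1$. The same is true of the Beurling transform on $\mathbb C$, whose kernel is $-1/\pi(\xi-\xi')^2$. Subtracting, we obtain
\[
\Big|\iint H(\xi,\xi')\,h(\xi)h(\xi')\,d^2\xi\,d^2\xi'\Big|\leq2\pi\|h\|^2_{L^2}
\]
for $h$ with compact support in $D$. Take for $h$ the conjugate of the reproducing kernel at $\xi_0$ of a subdomain $D'\Subset D$. This gives $|H(\xi_0,\xi_0)|\leq2\pi K_{D'}(\xi_0)$. Now let $D'$ exhaust $D$.

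For (1), the flat disc of radius $\ell_j/2$ about $z_j$ is embedded. In the coordinate $\xi=w^{1/\theta_j}$ it is a round disc, and $\xi^2S=O(1)$ on the circle of half its radius. On this circle $|w|$ is comparable to $\ell_j$. Integrating $Q/v$ over it and using \eqref{local} gives the claim.

For (2), on the core circle we have
\[
|\xi|^2K_D(\xi)=\frac1{2\pi\log(b/a)}+\frac2\pi\sum_{m\geq1}\frac{m}{(b/a)^m-(a/b)^m}\,.\qedhere
\]
\end{proof}

\textbf{Asymptotics near a collision of zeros.} In view of \eqref{tau}, the following lemma says that $\tau$ vanishes to order $2k(G)$ in $s-s_G$, up to a uniformly controlled error.

\begin{lemma}\label{collision}
Let $K$ be sufficiently large. Suppose that $x$ is typical, $\e\leq\ell(x)\leq2\e$, and all saddle connections of length at most $K\e$ belong to one collapsing graph $G$. Then
\[
\varphi=\frac{k(G)}{2s_G}+O\Big(\frac1{\e\log K}\Big)\,.
\]
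\end{lemma}
\begin{proof}
The edges of $G$ have lengths $|\rho(\gamma)s_G|$. So $|s_G|$ is comparable to $\e$, and all edges have length at most $c_0\e$ for a constant $c_0$.

Put $r=K\e/4$. To each face corresponds a collar of width $r$, made of rectangles along the edges and sectors at the corners. We claim that these collars are embedded in $C$, disjoint, and free of zeros. Suppose not, and consider the first width at which this fails. We get a straight segment of length at most $2r$ from $G$ to $G$ or to a zero. Its interior misses $G$ and the zeros, and it is perpendicular to $G$ at each endpoint that is not a zero.

If neither endpoint is a zero, translate the segment along the edges until it meets a zero, and keep a piece from that zero to $G$. If exactly one endpoint is a zero, slide the other endpoint along its edge until the segment meets a zero. In every case we obtain a saddle connection outside $G$ of length at most $2r+c_0\e\leq K\e$. This contradiction proves the claim.

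Let $G_0$ be a component of $G$, and $z_i$ one of its vertices. The form $v$ has zero periods on $G_0$. Hence $w=\int_{z_i}v$ is single-valued on the union of $G_0$ and its collars, and
\begin{equation}\label{wz}
w(z_j)=-s_G(\rho_j-\rho_i)\qquad\text{for }z_j\in G_0\,.
\end{equation}
On $G_0$ we have $|w|\leq c_1\e$ for a constant $c_1$. In a collar, $|w|$ differs from the distance to $G_0$ by at most $c_1\e$, and it increases along each normal ray beyond the distance $c_1\e$.

Therefore the part of the collar of a face $f$ where $2c_1\e<|w|<r-c_1\e$ is an annulus, and $w$ maps it onto a round annulus as a covering. The degree is the winding number of the normal direction, that is, $\theta_f$. So $\xi=w^{1/\theta_f}$ is a coordinate as in Lemma \ref{grunsky}(2), with $\log(b/a)$ comparable to $\log K$. On its core circle $|w|$ is comparable to $\e\sqrt K$.

The core circles bound a neighborhood of $G_0$. Apply the residue theorem on this neighborhood to $wQ/v$ and to $Q/v$. Use \eqref{local} on the core circles, and also at each $z_j$ with $w-w(z_j)$ in place of $w$. The result is
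\begin{align*}
\sum_{z_j\in G_0}\Big(w(z_j)\varphi_j+\frac{\kappa(\theta_j)}2\Big)&=\sum_{f}\frac{\kappa(\theta_f)}2+O\Big(\frac1{\log K}\Big)\,,\\
\sum_{z_j\in G_0}\varphi_j&=O\Big(\frac1{\e\sqrt K}\Big)\,,
\end{align*}
where $f$ runs over the faces of $G_0$. Together with \eqref{wz} this gives
\[
\sum_{z_j\in G_0}\rho_j\varphi_j=\frac{k(G_0)}{2s_G}+O\Big(\frac1{\e\log K}\Big)\,,
\]
with $k(G_0)$ defined by \eqref{weight}. Sum over the components of $G$. The zeros outside $G$ contribute $O(1/K\e)$ by Lemma \ref{grunsky}(1).
\end{proof}

\textbf{Mean curvature of the Hodge bundle.} We can now integrate the identity of Lemma \ref{curv}.

\begin{proposition}\label{mean}
The function $\Lambda_\rho$ is integrable, and
\[
\int_{\Mcal_1}\Lambda_\rho\,d\nu=\frac\pi{12}\,c(\Mcal,\rho)\,.
\]
\end{proposition}
\begin{proof}
Let $F$ be a smooth nondecreasing function equal to $0$ on $[0,1]$ and to $1$ on $[4,\infty)$. The function $f_\e=F(\ell^2/\e^2)$ has compact support and is Lipschitz along the leaves. Since $\nu$ is invariant under local translations, Lemma \ref{curv} gives
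\begin{equation}\label{parts}
6\int f_\e\Lambda_\rho\,d\nu=-\int\varphi\,\pb f_\e\,d\nu\,.
\end{equation}
The integrand on the right is supported on $\{\e\leq\ell\leq2\e\}$, and it is $O(\e^{-2})$ by Lemma \ref{grunsky}(1). We compare it with
\[
\Psi_\e(x)=\sum_G\frac{k(G)}2\,\frac{a_G^2}{\e^2}\,F'\Big(\frac{a_G^2|s_G|^2}{\e^2}\Big)\,.
\]
For every $a>0$ the integral of $a^2\e^{-2}F'(a^2|s|^2/\e^2)$ over $\mathbb C$ equals $\pi$. Applying \eqref{SV} separately for each value of $a_G$, we get
\[
\int\Psi_\e\,d\nu=\frac\pi2\,c(\Mcal,\rho)\,.
\]

Fix a large $K$. Let $Z_\e$ be the set of $x$ with two non-parallel saddle connections of length at most $K\e$. By (C), $\nu(Z_\e)=o(\e^2)$, so the integral of $\varphi\,\pb f_\e$ over $Z_\e$ tends to $0$. The same holds for $\Psi_\e$. Indeed, $\Psi_\e$ is supported on $\{\ell\leq2\e\}$ and is $O(\e^{-2}(\e/\ell)^{3/2})$ by (B). By (A), $\int_{\ell\leq2\e}(\e/\ell)^{7/4}d\nu=O(\e^2)$. H\"older's inequality then gives
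\[
\int_{Z_\e}|\Psi_\e|\,d\nu=O\big(\e^{-2}\,\e^{12/7}\,\nu(Z_\e)^{1/7}\big)=o(1)\,.
\]

Now let $x\notin Z_\e$ be typical. Both $\pb f_\e$ and $\Psi_\e$ vanish at $x$ unless $\e\leq\ell\leq2\e$ and the shortest saddle connection lies in a collapsing graph $G$. (Otherwise either $F'$ vanishes, or the shortest saddle connections have $\rho(\gamma)=0$ and $\ell$ is locally constant in $s$.) In the remaining case $G$ is the only graph contributing to $\Psi_\e$, and $\ell(x+s\rho)=a_G|s-s_G|$ for small $s$. Hence
\[
\pb f_\e=-s_G\,\frac{a_G^2}{\e^2}\,F'\Big(\frac{a_G^2|s_G|^2}{\e^2}\Big)\,,
\]
and Lemma \ref{collision} gives $-\varphi\,\pb f_\e=\Psi_\e+O(\e^{-2}/\log K)$.

Since $\nu\{\ell\leq2\e\}=O(\e^2)$, the right-hand side of \eqref{parts} equals
\[
\frac\pi2\,c(\Mcal,\rho)+O(1/\log K)+o(1)\,.
\]
Let $\e\to0$, using monotone convergence on the left, and then let $K\to\infty$.
\end{proof}

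\textbf{Lyapunov exponents.} We equip $H_1(C,\R)$ with the Hodge norm $\|c\|=\sup|\int_c\omega|$, where $\omega$ runs over holomorphic 1-forms with $\int_C|\omega|^2=1$. Let $A_t$ be the Gauss--Manin transport of $H_1(C,\R)$ along the path \eqref{bm}, and put $\Lambda=\sum_a\Lambda_{\rho^a}$. The leaves are not complete, so the existence of the path for all times needs a proof.

\begin{proposition}\label{brown}
Almost surely the path \eqref{bm} is defined for all $t$. The process is stationary and reversible, and $\sup_{t\leq1}\log\|A_t^{\pm1}\|$ is integrable. The Lyapunov exponents of $A_t$ have the form $\pm\lambda_i(x_0)$ with $\lambda_1\geq\ldots\geq\lambda_{g-1}\geq\lambda_g=0$, and almost surely
\begin{equation}\label{birk}
\lambda_1+\ldots+\lambda_{g-1}=\lim_{t\to\infty}\frac1t\int_0^t\Lambda(x_u)\,du\,.
\end{equation}
\end{proposition}
\begin{proof}
Kill the process when it leaves all compact sets, and let $P_t$ be its semigroup. Translation along a fixed path preserves $\nu$ where it is defined, and its inverse is translation along the reversed path. Hence $P_t$ is a symmetric contraction semigroup on $L^2(\nu)$.

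Let $f$ have compact support and be Lipschitz along the leaves. By the spectral theorem $t^{-1}\langle f,f-P_tf\rangle$ increases as $t\downarrow0$, and its limit is $\frac12\int|\nabla f|^2d\nu$, where $\nabla$ is the leafwise gradient. So
\[
\langle f,P_tf\rangle\geq\|f\|^2-\frac t2\int|\nabla f|^2d\nu\,.
\]
Take $f$ equal to $0$ for $\ell\leq\e^2$, equal to $1$ for $\ell\geq\e$, and linear in $\log\ell$ in between. By (A), $\int|\nabla f|^2d\nu=O(1/|\log\e|)$. Letting $\e\to0$ gives $\langle1,P_t1\rangle=1$. Thus the process is never killed, and it is stationary and reversible.

The rest follows Kontsevich \cite{Ko} and Forni \cite{Fo}. For a fixed real polyvector $c\neq 0$, the function $\log\|c\|$ on the Siegel space has gradient and Levi form bounded uniformly in $c$, by homogeneity. The same is then true of $\log\sum_i\|c_i\|^2$. The period map is holomorphic on the leaves, and $\Lambda$ is a constant multiple of the squared norm of its differential. Hence along the leaves these functions have gradient $O(\sqrt\Lambda)$ and Laplacian $O(\Lambda)$. Take for $\{c_i\}$ an orthonormal basis at $x_0$. Since $\Lambda\in L^1(\nu)$, It\^o's formula and Doob's inequality give the required integrability. (Note that $\|A_t^{-1}\|=\|A_t\|$, as $A_t$ is symplectic.)

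The Oseledets theorem now applies. The exponents are shift-invariant functions of a stationary Markov process, so they depend only on $x_0$. The plane dual to ${\rm Re}\,v$ and ${\rm Im}\,v$ is parallel along the leaves and has constant Hodge norm. Hence $\lambda_g=0$.

If $a_1,\ldots,a_g$ is the first half of a real symplectic basis, then
\[
\|a_1\wedge\ldots\wedge a_g\|^2=(\det Y)^{-1}.
\]
The generator $2\sum_a\p_a\pb_a$ therefore sends $\log\|a_1\wedge\ldots\wedge a_g\|$ to $\Lambda$. The martingale term in It\^o's formula has quadratic variation $O(\int_0^t\Lambda)$, which grows at most linearly. So this term is $o(t)$ almost surely. Thus each Lagrangian subspace from a countable dense set grows at the rate given by the right-hand side of \eqref{birk}. On the other hand, the Lagrangian subspaces growing at the rate $\lambda_1+\ldots+\lambda_g$ form an open dense set.
\end{proof}

Propositions \ref{mean} and \ref{brown} and the ergodic theorem yield the main result.

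\begin{theorem}\label{main}
Let $\Mcal$ be a $GL^+(2,\R)$-orbit closure in a stratum of holomorphic 1-forms, and let $\rho^1,\ldots,\rho^d$ be linearly independent isoperiodic classes tangent to $\Mcal$. Then the Lyapunov exponents of the Hodge bundle along the Brownian motion \eqref{bm} satisfy
\begin{equation}\label{formula}
\int_{\Mcal_1}(\lambda_1+\ldots+\lambda_{g-1})\,d\nu=\frac{\pi}{12}\sum_{a=1}^d c(\Mcal,\rho^a)\,,
\end{equation}
where $c(\Mcal,\rho)$ is the Siegel--Veech constant defined by \eqref{weight} and \eqref{SV}.
\end{theorem}

\begin{remark}
When the foliation is ergodic, the exponents are constant and the integral in \eqref{formula} can be dropped. This is the case, for instance, for the full isoperiodic foliation of the principal stratum \cite{Mc,CDF}. See \cite{CW} for other strata.
\end{remark}

For the strata more can be said.

\begin{theorem}\label{simple}
Let $\Mcal$ be a connected component of a stratum with $n\geq2$ zeros, and let $d\geq1$. Then almost everywhere
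\[
\lambda_1>\lambda_2>\ldots>\lambda_{g-1}>0\,.
\]
\end{theorem}

This is proved in Appendix \ref{app}. First we make \eqref{formula} explicit.

\smallskip
\emph{Example 1.} Let $\Mcal$ be a component of a stratum. On a typical surface a collapsing graph consists of $p\geq1$ homologous saddle connections joining two zeros $z_i\neq z_j$. Adding up the corner angles gives $\sum_f\theta_f=\theta_i+\theta_j-p$. Hence
\begin{equation}\label{kpos}
k(G)=p-\frac1{\theta_i}-\frac1{\theta_j}+\sum_f\frac1{\theta_f}>0\,.
\end{equation}
The possible configurations $\Ccal$ of such saddle connections and their Siegel--Veech constants $c(\Ccal)$ were determined by Eskin, Masur and Zorich \cite{EMZ}. The right-hand side of \eqref{formula} becomes
\[
\frac\pi{12}\sum_{i<j}D_{ij}\sum_{\Ccal:\,z_i\to z_j}k(\Ccal)\,c(\Ccal)\,,\qquad D_{ij}=\sum_a(\rho^a_i-\rho^a_j)^2\,.
\]
It is positive, because some saddle connection joins two zeros with $D_{ij}\neq0$.

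If the stratum is connected, then $\sum_{\Ccal:\,z_i\to z_j}c(\Ccal)=\theta_i\theta_j$ by \cite{CMSZ}, Theorem 1.3. The weight \eqref{kpos} is smallest for $p=1$, so
\[
\int(\lambda_1+\ldots+\lambda_{g-1})\,d\nu\;\geq\;\frac\pi{12}\sum_{i<j}D_{ij}\,\frac{m_im_j(m_i+m_j+2)}{m_i+m_j+1}\,.
\]

\smallskip
\emph{Example 2.} In the principal stratum there are two weights. A single saddle connection has $k=1/3$, and a homologous pair has $k=3$. Accordingly $\tau$ vanishes as $(s-s_G)^{2/3}$ and as $(s-s_G)^6$. These are the asymptotics $\tau\sim t$ and $\tau\sim t^3$ of \cite{KZ1,KZ2}, near forms with a double zero and near reducible curves.

Let $c_1$ and $c_2$ be the corresponding Siegel--Veech constants for a given pair of zeros, so that $c_1+c_2=4$. Let one zero move, that is, $d=1$ and $\rho=(1,0,\ldots,0)$. Then
\[
\int(\lambda_1+\ldots+\lambda_{g-1})\,d\nu=\frac\pi{12}(2g-3)\Big(\frac{c_1}3+3c_2\Big)=\frac\pi9\,(2g-3)(1+2c_2)\,.
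\]
In genus two $c_1=27/8$ and $c_2=5/8$ \cite{EMZ}, so the only positive exponent is
\[
\lambda_1=\frac\pi4\,.
\]
As $g\to\infty$ one has $c_1\to4$ (see Zorich's appendix to \cite{Ag}). Hence the average of the $g-1$ positive exponents tends to $2\pi/9$.

\begin{remark}
The proofs of Lemmas \ref{curv}--\ref{collision} also apply to the forms with simple poles studied in \cite{KZ2}. Two saddle connections that together separate the curve can have equal periods only if the residues on either side add up to zero. This accounts for the condition under which the coefficient $3$ appears in Theorem 1 of \cite{KZ2}. We do not claim an analog of Theorem \ref{main} for those spaces, since our proof needs a finite invariant measure.
\end{remark}

\appendix
\section{Simplicity of the spectrum}\label{app}

Here we prove Theorem \ref{simple}. As in the theory of random matrix products of Furstenberg, Guivarc'h--Raugi and Goldsheid--Margulis, simplicity is deduced from a Zariski density property. That property comes from Theorem \ref{main} and the fact that $SL(2,\R)$ permutes the leaves.

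Let $V_x\subset H_1(C,\R)$ be the subspace on which $v$ has zero periods. It is symplectic of dimension $2g-2$, and it is parallel along the leaves and along $SL(2,\R)$-orbits. Its exponents are $\pm\lambda_1,\ldots,\pm\lambda_{g-1}$. By Proposition \ref{mean} and Example 1, the real-analytic function $\Lambda\geq0$ is not identically zero. So it is positive almost everywhere, and \eqref{birk} gives
\begin{equation}\label{pos}
\lambda_1>0\quad\text{almost everywhere.}
\end{equation}

Call a measurable section of a bundle associated with $V$ \emph{parallel} if, off a null set, it is constant on the plaques of each foliation box. The transition density within a plaque is positive and absolutely continuous. So a section is parallel if and only if, for each $t$, it is almost surely preserved by $A_t$.

\begin{lemma}\label{hull}
Let $I_x$ be a parallel family of subspaces in the bundle associated with $V$ by an algebraic representation of $Sp(2g-2,\R)$. Then $I_x$ is invariant under $Sp(V_x)$ for almost every $x$.
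\end{lemma}
\begin{proof}
The vectors $\rho^a$ are real, so each $\sigma\in SL(2,\R)$ maps leaves to leaves. Hence the family $\sigma^*I$ is also parallel. Let $\mathfrak h_x\subset\mathfrak{sp}(V_x)$ be the Lie algebra of the common stabilizer of the subspaces $(\sigma^*I)_x$, $\sigma\in SL(2,\mathbb Q)$. The measurable family $\mathfrak h$ is invariant under $SL(2,\mathbb Q)$. By continuity in measure it is invariant under $SL(2,\R)$.

By Eskin, Filip and Wright \cite{EFW}, the algebraic hull of the $SL(2,\R)$-cocycle on $V$ is $Sp(2g-2,\R)$. Its adjoint representation is irreducible. So either $\mathfrak h_x=\mathfrak{sp}(V_x)$ almost everywhere, which is our claim, or $\mathfrak h_x=0$ almost everywhere.

Suppose that $\mathfrak h=0$, and enumerate $SL(2,\mathbb Q)$. For almost every $x$, a shortest initial segment of the sequence $(\sigma^*I)_x$ has finite stabilizer. The orbits of $Sp(2g-2,\R)$ on a finite product of Grassmannians are locally closed, so they admit a Borel cross-section. Consequently there is an equivariant Borel map assigning a Euclidean norm to each tuple with finite stabilizer. This produces a parallel norm on $V$. By Poincar\'e recurrence all exponents of $V$ vanish, contrary to \eqref{pos}.
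\end{proof}

We also use the following theorem of Ledrappier \cite{Le}. Let $T$ be an invertible measure-preserving transformation of a standard probability space. Let $\mathcal B$ be a $\sigma$-algebra with $T^{-1}\mathcal B\subset\mathcal B$ whose translates generate the full $\sigma$-algebra. Let $A$ be a $\mathcal B$-measurable map to $GL(m,\R)$ with $\log\|A^{\pm1}\|$ integrable. If all Lyapunov exponents of $A$ coincide almost everywhere, then every measurable family of probability measures $\mu_\omega$ on $\R P^{m-1}$ with $A(\omega)\mu_\omega=\mu_{T\omega}$ is $\mathcal B$-measurable.

\begin{proof}[Proof of Theorem \ref{simple}]
Extend the process to negative times. Given $x_0=x$, its past and future are independent and have the same law. Restrict to an invariant set of positive measure on which the multiplicities of the exponents are constant, and let $V_x=\bigoplus E_i$ be the Oseledets decomposition. The forward Oseledets flag $F^+$ depends only on the future, and the backward flag $F^-$ depends only on the past. They are opposite symplectic flags, nontrivial by \eqref{pos}. For any two opposite flags, intersection gives a canonical identification of their graded pieces. In our case it is ${\rm gr}_iF^-\cong E_i\cong{\rm gr}_iF^+$.

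Let $\Sigma_x$ be the support of the law of $F^+$ given $x_0=x$. By the Markov property, $\Sigma_{x_t}\subset A_t\Sigma_{x_0}$ almost surely. Reversibility gives the opposite inclusion. Embed the flag variety equivariantly in a projective space, and apply Lemma \ref{hull} to the forms of each degree that vanish on $\Sigma_x$. (Take $I_x=0$ outside our invariant set.) It follows that $\Sigma_x$ is Zariski dense in the flag variety for almost every $x$. The same holds for the law of $F^-$.

Suppose that $\dim E_i\geq2$ for some $i$. Since projective space is compact, there is a family $\mu$ of probability measures on $P(E_i)$ that is invariant under the time-one map. Apply Ledrappier's theorem to ${\rm gr}_iF^+$, and to ${\rm gr}_iF^-$ with time reversed. As a measure on $P({\rm gr}_iF^+)$, $\mu$ depends only on the future. As a measure on $P({\rm gr}_iF^-)$, it depends only on the past.

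Fix a generic $x$ and a generic past, with flag $F_0^-$ and measure $\mu_0$. Let $\Gamma\subset GL({\rm gr}_iF_0^-)$ be the Zariski closure of the stabilizer of $\mu_0$. By Furstenberg's lemma \cite{Fu}, either $\Gamma$ is compact modulo scalars, or a subgroup of finite index in $\Gamma$ is reducible. Sample futures and pasts independently to form a closed chain
\[
F_0^-,\;F_1^+,\;F_1^-,\;\ldots,\;F_N^+,\;F_0^-\,.
\]
Almost surely consecutive flags are opposite, and the identifications of their $i$-th graded pieces match the corresponding measures. So the composite of these identifications lies in $\Gamma$. It is a rational function of the flags. By Zariski density it lies in $\Gamma$ for \emph{every} closed chain in which consecutive flags are opposite.

Fix a flag $F_0^+$ opposite to $F_0^-$, and let $U^\pm$ be the unipotent radicals of the stabilizers of $F_0^\pm$. The flags are nontrivial, so $U^+$ and $U^-$ generate $Sp(V_x)$. Write an element $l$ of the common stabilizer of $F_0^\pm$ as a product $u_1\cdots u_M$ of elements of $U^\pm$, and put $g_j=u_1\cdots u_j$. In the sequence of pairs $(g_jF_0^-,g_jF_0^+)$ each step keeps one flag and acts trivially on its graded pieces. This gives a closed chain whose composite is the action of $l$ on ${\rm gr}_iF_0^-$.

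Thus $\Gamma$ contains the full linear group if the exponent of $E_i$ is nonzero, and the full symplectic group if it is zero. Either conclusion contradicts Furstenberg's lemma. Hence all $E_i$ are lines. A zero exponent would have even multiplicity, so it does not occur in $V$.
\end{proof}

\end{document}
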